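# The Balian–Low theorem for arbitrary time-frequency sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the classical Balian–Low theorem with no assumption on the index set: the window of every Gabor Riesz basis has infinite uncertainty product. More precisely, if a Gabor frame or Riesz sequence has lower bound $A$ and uncertainty product $\Delta$, its density differs from the critical value by at least $ce^{-C\Delta/A}$. This is sharp up to the absolute constants $c$ and $C$. We also extend the quantitative and the finite Balian–Low theorems of Nitzan and Olsen to arbitrary index sets. The density results hold on $\mathbb R^d$ and on every second countable locally compact abelian group with a Euclidean factor.

## 1. Introduction

### 1.1 The problem

Let $G$ be a second countable locally compact abelian group. By the structure theorem, $G=\mathbb R^d\times G_0$, where $G_0$ has a compact open subgroup $K$. We assume $d\ge1$. The results are already new for $G=\mathbb R$.

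For $(x,\xi)\in\Xi=G\times\widehat G$, put $\pi(x,\xi)f(y)=\xi(y)f(y-x)$. For a countable set $\Lambda\subset\Xi$ and $0\neq g\in L^2(G)$, the Gabor system $\mathcal G(g,\Lambda)=(\pi(\lambda)g)_{\lambda\in\Lambda}$ has synthesis operator
$$D_g:\ell^2(\Lambda)\to L^2(G),\qquad D_g\delta_\lambda=\pi(\lambda)g .$$
The system is a *frame* with bounds $A,B>0$ if $A\le D_gD_g^*\le B$. It is a *Riesz sequence* if $A\le D_g^*D_g\le B$, and a *Riesz basis* if it is both.

Let $\rho^\pm(\Lambda)$ be the upper and lower Beurling densities; Section 2 gives the definition for general $G$. Frames have $\rho^-\ge1$ and Riesz sequences have $\rho^+\le1$ (see [RS] for the Euclidean case).

Let $X$ be multiplication by the first real coordinate $x_1$, and let $P$ be the Fourier multiplier $\xi_1$. Define
$$\Delta(g)=\inf_{s,t\in\mathbb R}\|(X-s)g\|\,\|(P-t)g\| .$$
Heisenberg's inequality says that $\Delta(g)\ge\|g\|^2/4\pi$. The classical theorem of Balian and Low says that $\Delta(g)=\infty$ if $\mathcal G(g,\mathbb Z^2)$ is a Riesz basis of $L^2(\mathbb R)$; see [G, Chapter 8]. We settle the question of whether this holds for every index set $\Lambda$.

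### 1.2 Previous results

To my knowledge, the best previous results are the following. Each restricts either the set or the window.

* **Symmetric orthonormal bases.** Gröchenig, Han, Heil and Kutyniok [GHHK] proved the classical theorem for orthonormal bases with $\Lambda=-\Lambda$.
* **Lattices.** For frames on lattices of critical density in $\mathbb R^{2d}$, it follows from [GHHK] and a theorem of Lee, Philipp and Voigtlaender [LPV], as Caragea and Pfander observed [CP, Theorem 1.1]. The paper [CP] also determines the possible modulation-space regularity of frame windows, except on symplectically irrational lattices of critical density.
* **Windows in the Feichtinger algebra $M^1$.** For such windows and arbitrary sets, strict density inequalities are due to Ascensi, Feichtinger and Kaiblinger [AFK] and to Gröchenig, Ortega-Cerdà and Romero [GOR]. The recent extensions [LMZ, EV] also assume $M^1$ or smooth windows. Finite second moments do not imply membership in $M^1$ in any dimension: that requires moments of order greater than $2d$.
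* **Quantitative forms.** For $\Lambda=\mathbb Z^2$, Nitzan and Olsen [NO1] proved a sharp tail estimate. It implies both the classical theorem and Gautam's $(p,q)$ version [Ga]. They also proved a finite version for lattices [NO2], conjectured by Lammers and Stampe. The degeneration of frame bounds near the critical density is studied in [BGL, GRS], for Gaussian and weighted $M^1$ windows.

### 1.3 New results

Throughout, $c$ and $C$ denote positive absolute constants.

**Theorem 1.** *Let $\Lambda\subset\Xi$ be any countable set.*

*(a) If $\mathcal G(g,\Lambda)$ is a frame with lower bound $A$, then $\rho^-(\Lambda)\ge1+ce^{-C\Delta(g)/A}$.*

*(b) If $\mathcal G(g,\Lambda)$ is a Riesz sequence with lower bound $A$, then $\rho^+(\Lambda)\le1-ce^{-C\Delta(g)/A}$.*

*In particular, every Gabor Riesz basis has $\Delta(g)=\infty$.*

The quantitative bounds appear to be new even for lattices in $\mathbb R^2$. Their exponential form cannot be improved.

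**Theorem 2.** *For $\frac12\le\rho<1$ there is $g\in L^2(\mathbb R)$ such that $\mathcal G(g,\rho^{-1/2}\mathbb Z^2)$ is orthonormal, $\mathcal G(g,\rho^{1/2}\mathbb Z^2)$ is a tight frame with bound $1/\rho$, and $\Delta(g)\le C\log\frac1{1-\rho}$. Consequently, in this range,*
$$\inf\{\Delta(g):\ \mathcal G(g,\Lambda)\text{ orthonormal in }L^2(\mathbb R),\ \rho^+(\Lambda)\ge\rho\}\ \asymp\ \log\frac1{1-\rho}.$$

Next, put
$$\mathcal T_g(R,L)=\int_{|x_1|>R}|g|^2+\int_{|\xi_1|>L}|\hat g|^2 .$$

**Theorem 3.** *Let $\mathcal G(g,\Lambda)$ be a frame or Riesz sequence with bounds $A,B$, and let $\rho\in\{\rho^-(\Lambda),\rho^+(\Lambda)\}$ be positive. For all $R,L>0$ with $RL\ge1$,*
$$\frac{\mathcal T_g(R,L)}{A}+\Big|1-\frac1\rho\Big|\ \ge\ \frac{cA}{B\,RL}.$$

For a Riesz basis we have $\rho=1$. Theorem 3 is then the Nitzan–Olsen estimate for arbitrary $\Lambda$.

Recall that $g\in M^p_s(\mathbb R^d)$ means that $\langle z\rangle^s\langle g,\pi(z)\varphi\rangle\in L^p(\mathbb R^{2d})$, where $\varphi$ is the normalized Gaussian and $\langle z\rangle=(1+|z|^2)^{1/2}$.

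**Corollary 4.** *A frame $\mathcal G(g,\Lambda)$ has $\rho^->1$, and a Riesz sequence has $\rho^+<1$, under either of these hypotheses:*

*(i) $\int|x_1|^p|g|^2+\int|\xi_1|^q|\hat g|^2<\infty$, where $1<p<\infty$ and $\frac1p+\frac1q=1$.*

*(ii) $G=\mathbb R^d$ and $g\in M^p_s$, where*
$$s\ge2-\tfrac2p\ \ (1\le p\le2),\qquad s\ge d+1-\tfrac{2d}p\ \ (2<p<\infty),\qquad s>d+1\ \ (p=\infty).$$

The range in (ii) is exactly the nonexistence range found in [CP] for symplectically rational lattices of critical density, so it is sharp. The corollary establishes nonexistence in this range for every set of critical density, including the irrational lattices excluded in [CP]. We do not address existence on those lattices.

**Theorem 5.** *On $\ell^2(\mathbb Z/n\mathbb Z)$, let $Mf(k)=e^{2\pi ik/n}f(k)$ and $Tf(k)=f(k-1)$. For any basis $f_1,\dots,f_n$ with lower Riesz bound $A$, and any unimodular numbers $u_j,v_j$,*
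$$\sum_{j=1}^n\big(\|(M-u_j)f_j\|^2+\|(T-v_j)f_j\|^2\big)\ge cA\log(cn).$$
*In particular, if some $n$ time-frequency shifts of $g$ form such a basis, then $n(\|Mg-g\|^2+\|Tg-g\|^2)\ge cA\log(cn)$.*

### 1.4 Method

An arbitrary set $\Lambda$ has no group structure and no Zak transform. We instead cut $\Xi$ into unit cells, which are cubes when $G=\mathbb R^d$. For general $G$ we use a device of Bastianoni and Cordero [BC], who build on Gröchenig and Strohmer [GS]. To handle a quasi-lattice, which need not be a group, they pass to its image modulo $K\times K^\perp$, which is a discrete group. They then majorize Gabor matrices by local Wiener amalgam norms of a short-time Fourier transform, regarded as functions on that group.

We apply this device to an arbitrary $\Lambda$, using local $L^2$ norms. It shows that every bounded synthesis operator almost commutes with large localization operators. This produces a C\*-algebra with a trace (Section 2). The use of localization operators to measure density goes back to Landau [L]; compare also [RS].

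In this algebra we use the winding-number obstruction for almost commuting unitaries [V, EL], in the tracial form of de la Harpe and Skandalis [HS]. It keeps the synthesis operator away from every operator that is smooth at a given scale. Comparison with a smoothed window is also the strategy of [NO1]. Summing over dyadic scales gives the logarithm.

## 2. A trace from the quotient group

Write $\Xi=\mathbb R^{2d}\times G_0\times\widehat G_0$. Normalize the dual Haar measures so that $|K|=|K^\perp|=1$. Consider the countable abelian group
$$\mathbb D=\mathbb Z^{2d}\times(G_0/K)\times(\widehat G_0/K^\perp).$$
Choose a representative $\gamma_k\in\Xi$ of each $k\in\mathbb D$. These points form a quasi-lattice. Put
$$Q=[0,1)^{2d}\times K\times K^\perp,\qquad Q_k=\gamma_k+Q .$$
The cells $Q_k$ have measure one and partition $\Xi$. Although the $\gamma_k$ need not form a group, we have
$$Q_k-Q_l=\gamma_{k-l}+(Q-Q).\tag{1}$$

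A *Følner sequence* is a sequence of nonempty finite sets $\Phi_n\subset\mathbb D$ with $\#((\Phi_n+k)\triangle\Phi_n)=o(\#\Phi_n)$ for each $k$. Put $\Omega_n=\bigcup_{k\in\Phi_n}Q_k$. We call $\rho$ *a density* of $\Lambda$ if
$$\#(\Lambda\cap\Omega_n)/|\Omega_n|\to\rho$$
along some Følner sequence. Let $\rho^-(\Lambda)$ and $\rho^+(\Lambda)$ be the infimum and supremum of the densities. For $G=\mathbb R^d$ and sets satisfying (2) below, these are the usual Beurling densities, and they are attained along cubes. It suffices to prove Theorems 1 and 3 for each density $\rho$.

Suppose that $D_g$ is bounded. Then
$$\sup_k\#(\Lambda\cap Q_k)<\infty.\tag{2}$$
Indeed, $|\langle g,\pi(w)g\rangle|\ge\|g\|^2/2$ on a neighbourhood $O$ of $0$. Applying $D_g^*$ to $\pi(z)g$ bounds $\#(\Lambda\cap(z+O))$ uniformly in $z$, and finitely many translates of $O$ cover $Q$.

Fix a density $\rho$ and a Følner sequence realizing it. Fix a unit vector $\varphi\in L^2(G)$. The short-time Fourier transform $\mathcal Vf(z)=\langle f,\pi(z)\varphi\rangle$ is an isometry from $L^2(G)$ to $L^2(\Xi)$. The localization operator $L_\Omega=\mathcal V^*1_\Omega\mathcal V$ is positive and has trace $|\Omega|$.

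Let $\mathcal H=\ell^2(\Lambda)\oplus L^2(G)$, and let $E$ and $F$ be the projections onto the first and second summands. Operators between the summands are extended by zero. Let $\chi_n$ be the coordinate projection onto $\ell^2(\Lambda\cap\Omega_n)$, and put $\Pi_n=\chi_n\oplus L_{\Omega_n}$. Write $\|\cdot\|_1$ for the trace norm, fix a free ultrafilter $\mathcal U$, and define
$$\mathcal A=\{Y\in B(\mathcal H):\|[Y,\Pi_n]\|_1=o(|\Omega_n|)\},\qquad \tau_0(Y)=\lim_{\mathcal U}\frac{\operatorname{Tr}(Y\Pi_n)}{|\Omega_n|}.$$

**Lemma 6.** *$\mathcal A$ is a unital C\*-algebra and $\tau_0$ is a positive trace on it. The algebra contains $E$, $F$, all bounded diagonal operators on $\ell^2(\Lambda)$, all $\pi(z)$, and every bounded $D_f$ with $f\in L^2(G)$. Moreover,*
$$\tau_0(E)=\rho,\qquad\tau_0(F)=1,\qquad\tau_0(D_f^*D_f)=\rho\|f\|^2 .$$

*Proof.* By the Leibniz rule, $\mathcal A$ is a $*$-algebra. It is norm closed because $\|\Pi_n\|_1=O(|\Omega_n|)$. The functional $\tau_0$ is positive, and it is tracial because $\operatorname{Tr}([Y,Z]\Pi_n)=\operatorname{Tr}(Y[Z,\Pi_n])$. The three values follow directly from the definition. The diagonal operators, $E$ and $F$ commute with $\Pi_n$.

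Since $\pi(z)L_\Omega\pi(z)^*=L_{\Omega+z}$, we have $\|[\pi(z),\Pi_n]\|_1\le|(\Omega_n+z)\triangle\Omega_n|$. This is $o(|\Omega_n|)$, because $Q+z$ is covered by finitely many cells.

It remains to treat $D_f$. Define a majorant on the quotient group by
$$w(j)=\int_{\gamma_j+(Q-Q)}|\mathcal Vf|^2,\qquad\text{so that}\qquad\sum_{j\in\mathbb D}w(j)\le4^d\|f\|^2 .$$
We have $|\mathcal V\pi(\lambda)f(z)|=|\mathcal Vf(z-\lambda)|$. Hence (1) gives
$$\|1_{Q_k}\mathcal VD_f\delta_\lambda\|^2\le w(k-l)\qquad(\lambda\in\Lambda\cap Q_l).$$
By (2), the sum
$$\|1_{\Omega_n}\mathcal VD_f(1-\chi_n)\|_{HS}^2+\|1_{\Omega_n^c}\mathcal VD_f\chi_n\|_{HS}^2$$
is at most a constant times $\sum_jw(j)\,\#((\Phi_n+j)\triangle\Phi_n)$. By dominated convergence, this is $o(|\Omega_n|)$. Finally,
$$[\Pi_n,D_f]=(\mathcal V^*1_{\Omega_n})\big(1_{\Omega_n}\mathcal VD_f(1-\chi_n)\big)-\mathcal V^*\big(1_{\Omega_n^c}\mathcal VD_f\chi_n\big)\chi_n .$$
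Both $\mathcal V^*1_{\Omega_n}$ and $\chi_n$ have Hilbert–Schmidt norm $O(|\Omega_n|^{1/2})$. Thus $D_f\in\mathcal A$. ∎

The common majorant $w$ is where we use that all vectors are shifts of one window. Some such hypothesis is necessary: Bourgain [B] constructed an orthonormal basis of $L^2(\mathbb R)$ with uniformly bounded uncertainty products.

For a frame, $S=(D_gD_g^*)^{-1/2}D_g\in\mathcal A$ satisfies $SS^*=F$ and $S^*S\le E$, so $\rho\ge1$. In the same way, $\rho\le1$ for a Riesz sequence. If $\rho=0$ there is nothing more to prove, so assume $\rho>0$. Set $\tau=\tau_0/\rho$ and $\|Y\|_\tau=\tau(Y^*Y)^{1/2}$. Then
$$\tau(E)=1,\qquad\tau(F)=1/\rho,\qquad\|D_f\|_\tau=\|f\|.\tag{3}$$

Let $M_a=e^{2\pi iaX}$ and $T_b=e^{-2\pi ibP}$. Both are time-frequency shifts. Define unitaries in $\mathcal A$ by
$$U_a=\operatorname{diag}\big(e^{2\pi iax_1(\lambda)}\big)\oplus M_a,\qquad V_b=\operatorname{diag}\big(e^{-2\pi ib\xi_1(\lambda)}\big)\oplus T_b .$$
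The commutation relations give
$$U_aV_b=(E+e^{2\pi iab}F)V_bU_a,\qquad U_aD_fU_a^*=D_{M_af},\qquad V_bD_fV_b^*=D_{T_bf}.\tag{4}$$

## 3. Three estimates in a tracial C\*-algebra

In this section $\mathcal A$ is any unital C\*-algebra with a positive trace $\tau$. Let $E$ and $F=1-E$ be projections with $\tau(E)=1$, and put
$$\varepsilon=|\tau(E)-\tau(F)| .$$

A *$\theta$-pair* is a pair of unitaries $U,V\in\mathcal A$ that commute with $E$ and satisfy
$$UV=(E+\omega F)VU,\qquad\omega=e^{2\pi i\theta}.$$
We write $\alpha Y=UYU^*$ and $\beta Y=VYV^*$. These maps preserve both $\|\cdot\|$ and $\|\cdot\|_\tau$. We call $S\in F\mathcal AE$ *expanding* if $S^*S\ge E$ or $SS^*\ge F$.

### 3.1 The obstruction at one scale

**Proposition 7.** *Let $U,V$ be a $\theta$-pair with $0<\theta\le\frac1{25}$, and let $S$ be expanding. If $Z\in F\mathcal AE$ satisfies $\|\alpha Z-Z\|\le\frac1{25}$ and $\|\beta Z-Z\|\le\frac1{25}$, then*
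$$\theta\le2\varepsilon+16\|S-Z\|_\tau^2 .$$

*Proof.* Put $\delta=2\pi/25$, $H=Z+Z^*$ and $\Gamma=E-F$. Then $\Gamma H=-H\Gamma$ and $\|\alpha H-H\|=\|\alpha Z-Z\|$, and likewise for $\beta$.

*Step 1: a path of almost invariant projections.* Let $\psi$ be the odd function with $\psi'(s)=2\pi(1-2|s|)_+$. Thus $\psi(s)=\pi/2$ for $s\ge\frac12$. The triangle function is positive definite, so
$$\psi(s)=\int\frac{e^{irs}-1}{ir}\,d\mu(r)$$
for a positive measure $\mu$ of mass $2\pi$. For self-adjoint $H,H'$ we have $\|e^{irH}-e^{irH'}\|\le|r|\,\|H-H'\|$. Hence $\|\alpha\psi(H)-\psi(H)\|\le\delta$, and likewise for $\beta$.

Let $W_t=e^{it\psi(H)}$ and $p_t=W_tEW_t^*$. Since $\Gamma$ anticommutes with $\psi(H)$,
$$2p_t-1=W_{2t}\Gamma.\tag{5}$$
It follows that $\|[U,p_t]\|\le\delta$ and $\|[V,p_t]\|\le\delta$ for $0\le t\le1$.

*Step 2: a homotopy invariant.* Write $p=p_t$, $p^\perp=1-p$, $u=pUp$ and $v=pVp$. Each of $u^*u$, $uu^*$, $v^*v$, $vv^*$ is at least $(1-\delta^2)p$. So $u$ and $v$ are invertible in $p\mathcal Ap$, with inverses of norm at most $(1-\delta^2)^{-1/2}$. Since $UV-\omega VU=(1-\omega)EVU$,
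$$r:=uv-\omega vu=(1-\omega)\,pEVUp-pUp^\perp Vp+\omega\,pVp^\perp Up.\tag{6}$$
Put $k=\bar\omega\,uvu^{-1}v^{-1}$. Then $y:=k-p=\bar\omega\,ru^{-1}v^{-1}$. As $|1-\omega|\le\delta$,
$$\|y\|\le\frac{\delta+2\delta^2}{1-\delta^2}<\frac12 .$$
We may therefore define $\log k=\sum_{n\ge1}(-1)^{n-1}y^n/n$.

We claim that $\tau(\log k)$ does not depend on $t$. After conjugation by $W_t^*$, the elements $u,v,k$ become smooth paths of invertible elements in the fixed algebra $E\mathcal AE$. Termwise differentiation and the trace property give $\frac d{dt}\tau(\log k)=\tau(k'k^{-1})$. The expression $\tau(z'z^{-1})$ is additive under products of invertible paths $z$. It therefore vanishes on a constant multiple of a multiplicative commutator, which proves the claim.

At $t=0$ we have $p=E$ and $uv=vu$, so $k=\bar\omega E$. Hence, for all $t\in[0,1]$,
$$\tau(\log k)=-2\pi i\theta.\tag{7}$$

*Step 3: the estimate at $t=1$.* Now let $p=p_1$ and $\sigma=\|p-F\|_\tau$. We have $\log k=rz$, where
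$$z=\bar\omega\,u^{-1}v^{-1}\sum_{n\ge0}\frac{(-y)^n}{n+1},\qquad\|z\|\le\frac{2\log2}{1-\delta^2}<\frac32 .$$
Since $pE=(p-F)E$, both factors in $pEVUp=(pE)(VUEp)$ have $\tau$-norm at most $\sigma$. Since $U$ and $V$ commute with $F$, the commutators $[U,p]$ and $[V,p]$ have $\tau$-norm at most $2\sigma$. The same bound therefore holds for $pUp^\perp$, $p^\perp Up$, $pVp^\perp$ and $p^\perp Vp$. By (6), (7) and Cauchy–Schwarz,
$$2\pi\theta\le\tfrac32(\delta+8)\sigma^2\le4\pi\sigma^2.\tag{8}$$

*Step 4: bounding $\sigma$.* Let $q=\cos\psi(H)$. It is an even function of $H$, so it commutes with $E$ and $F$. By (5),
$$p-F=\tfrac12(W_2+1)\Gamma=W_1q\Gamma .$$
Hence $\sigma^2=\tau(q^2)=\|qE\|_\tau^2+\|qF\|_\tau^2$.

The element $q\sin\psi(H)$ anticommutes with $\Gamma$, so its product with $\Gamma$ has trace zero. Therefore
$$\tau(E)-\tau(F)=\tau(p-F)=\tau(q^2\Gamma)=\|qE\|_\tau^2-\|qF\|_\tau^2 .$$
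Combining the two identities,
$$\sigma^2=\varepsilon+2\min\{\|qE\|_\tau^2,\|qF\|_\tau^2\}.\tag{9}$$

The function $\cos\psi$ vanishes outside $[-\frac12,\frac12]$, so $qH^2q\le q^2/4$. Also $H^2=Z^*Z+ZZ^*$. If $S^*S\ge E$, then
$$\|qE\|_\tau\le\|SqE\|_\tau\le\|ZqE\|_\tau+\|S-Z\|_\tau\le\tfrac12\|qE\|_\tau+\|S-Z\|_\tau .$$
So $\|qE\|_\tau\le2\|S-Z\|_\tau$. If instead $SS^*\ge F$, the same argument with $S^*$ and $Z^*$ gives $\|qF\|_\tau\le2\|S-Z\|_\tau$. In both cases (9) gives $\sigma^2\le\varepsilon+8\|S-Z\|_\tau^2$, and (8) finishes the proof. ∎

### 3.2 Polar parts

The next lemma is a standard kind of perturbation bound. We include its proof.

**Lemma 8.** *Let $D\in F\mathcal AE$, and suppose that $Y=(D^*D)^{1/2}$ is invertible in $E\mathcal AE$. Put $S=DY^{-1}$. Let $\alpha$ be conjugation by a unitary of $\mathcal A$ that commutes with $E$. Then*
$$\|\alpha S-S\|_\tau\le3\min\big\{\|Y^{-1}\|\,\|\alpha D-D\|_\tau,\ \|Y^{-1}\|_\tau\,\|\alpha D-D\|\big\}.$$

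*Proof.* Let $m$ be the minimum, and let primes denote images under $\alpha$. Put $N=D-D'$ and $J=E-S^*S'$. From $D=SY$ and $S^*S=E$ we obtain $YJ+JY'=S^*N-N^*S'$. Thus
$$J+Y^{-1}JY'=Y^{-1}(S^*N-N^*S').$$
The right side has $\tau$-norm at most $2m$. Multiply on the left by $J^*$ and take the trace. Since $\tau(J^*Y^{-1}JY')\ge0$, we get $\|J\|_\tau\le2m$. Finally,
$$S-S'=SJ+(F-SS^*)N(Y')^{-1},$$
and the last term has $\tau$-norm at most $m$. ∎

### 3.3 Summing over scales

**Proposition 9.** *For every $\theta$-pair with $\theta>0$ and every expanding $D$,*
$$\|\alpha D-D\|_\tau^2+\|\beta D-D\|_\tau^2\ \ge\ c\,\theta\log\frac c{\theta+\varepsilon}.$$

*Proof.* Apply Lemma 8 to $D$, or to $D^*$ with $E$ and $F$ exchanged. (The lemma does not use the normalization of $\tau$.) Here $\|Y^{-1}\|\le1$. So, at the cost of a factor $9$, we may replace $D$ by its polar part $S$. This element is expanding and has $\|S\|\le1$.

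Put $\theta_0=1/(5000\pi)$ and $C_1=32\cdot425^2$. We first show that every $\theta$-pair with $0<\theta\le\theta_0$ satisfies
$$\theta\le2\varepsilon+C_1\big(\|(\alpha-1)^2S\|_\tau^2+\|(\beta-1)^2S\|_\tau^2\big).\tag{10}$$

Let $m(\alpha)=\frac1{101}\sum_{|j|\le50}\alpha^j$ and $Z=m(\alpha)m(\beta)S$. Telescoping gives $\|\alpha Z-Z\|\le\frac2{101}$. On $F\mathcal AE$ we have $\alpha\beta=\omega\beta\alpha$. So the commutator of $\beta$ and $m(\alpha)$ has norm at most $100\pi\theta\le\frac1{50}$ there. Hence $\|\beta Z-Z\|\le\frac2{101}+\frac1{50}\le\frac1{25}$.

Next,
$$1-m(\alpha)=-\frac1{101}\sum_{j=1}^{50}\alpha^{-j}(\alpha^j-1)^2,\qquad\|(\alpha^j-1)^2S\|_\tau\le j^2\|(\alpha-1)^2S\|_\tau ,$$
and the same holds for $\beta$. Since $S-Z=(1-m(\alpha))S+m(\alpha)(1-m(\beta))S$, we obtain
$$\|S-Z\|_\tau\le425\big(\|(\alpha-1)^2S\|_\tau+\|(\beta-1)^2S\|_\tau\big).$$
Proposition 7 now gives (10).

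Return to the given pair. For $j\ge0$, put
$$e_j=4^{-j}\big(\|(\alpha^{2^j}-1)S\|_\tau^2+\|(\beta^{2^j}-1)S\|_\tau^2\big).$$
For any linear map $\gamma$ preserving $\|\cdot\|_\tau$, the parallelogram law gives
$$\|(\gamma-1)^2S\|_\tau^2=4\|(\gamma-1)S\|_\tau^2-\|(\gamma^2-1)S\|_\tau^2 .$$
Therefore
$$\|(\alpha^{2^j}-1)^2S\|_\tau^2+\|(\beta^{2^j}-1)^2S\|_\tau^2=4^{j+1}(e_j-e_{j+1}).$$
In particular, $(e_j)$ is nonincreasing.

The unitaries $U^{2^j},V^{2^j}$ form a $4^j\theta$-pair. By (10),
$$e_j-e_{j+1}\ge\frac\theta{8C_1}\qquad\text{whenever}\quad4\varepsilon\le4^j\theta\le\theta_0 .$$
The number of such $j\ge0$ is at least $\log_4\frac{\theta_0}{16(\theta+\varepsilon)}$. Summing over them gives the required lower bound for $e_0$. ∎

## 4. Proofs of the lower bounds

For Theorems 1 and 3 we use the algebra of Section 2. There $\varepsilon=|1-1/\rho|$, the operator $D_g/\sqrt A$ is expanding, and $U_a,V_b$ form an $ab$-pair by (4).

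**Proof of Theorem 1.** Replacing $g$ by a time-frequency shift does not change the frame or Riesz bounds. So it suffices to prove the estimates with $\|Xg\|\,\|Pg\|$ in place of $\Delta(g)$. Section 2 covers the case where this product is infinite, so assume that it is finite.

By (3) and (4),
$$\|U_aD_gU_a^*-D_g\|_\tau=\|M_ag-g\|\le2\pi a\|Xg\|,$$
and similarly for $V_b$ and $P$. Proposition 9 gives, for all $a,b>0$,
$$\frac{4\pi^2}A\big(a^2\|Xg\|^2+b^2\|Pg\|^2\big)\ge c\,ab\log\frac c{ab+\varepsilon}.$$
Choose $a\|Xg\|=b\|Pg\|$, divide by $ab$, and let $ab\to0$. We obtain
$$\Big|1-\frac1\rho\Big|\ge\eta:=c\exp\Big(-\frac{8\pi^2\|Xg\|\,\|Pg\|}{cA}\Big).$$
We may assume $c\le1$. For a frame, $\rho\ge1$, and hence $\rho\ge1+\eta$. For a Riesz sequence, $\rho\le1$, and hence $\rho\le(1+\eta)^{-1}\le1-\eta/2$. ∎

**Proof of Theorem 3.** For a function $m$ on $\mathbb R$, write $\|m\|_{\mathsf A}=\|\hat m\|_{L^1}$. This norm is invariant under dilations. We have $m(X)f=\int\hat m(s)M_sf\,ds$, and $\|D_{M_sf}\|=\|D_f\|$ by (4). The same reasoning applies to $P$. Hence
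$$\|D_{m(X)f}\|\le\|m\|_{\mathsf A}\|D_f\|,\qquad\|D_{m(P)f}\|\le\|m\|_{\mathsf A}\|D_f\|.\tag{11}$$

Fix $\kappa\in C_c^\infty(\mathbb R)$ with $0\le\kappa\le1$ and $\kappa=1$ on $[-1,1]$. There is $C_0\ge1$ such that, for all real $s$,
$$\|\kappa\|_{\mathsf A}\le C_0,\qquad\|(e^{2\pi is\,\cdot}-1)\kappa\|_{\mathsf A}\le C_0|s|,\qquad\|\kappa(\cdot-s)-\kappa\|_{\mathsf A}\le C_0|s| .$$
Let $h=\kappa(X/R)\kappa(P/L)g$. Then $D_h$ is bounded by (11), so it lies in $\mathcal A$. Also
$$\|g-h\|^2\le\big(\|(1-\kappa(X/R))g\|+\|(1-\kappa(P/L))g\|\big)^2\le2\,\mathcal T_g(R,L).$$

By (11), $\|D_{M_ah-h}\|\le C_0^2\,aR\sqrt B$. Next,
$$T_bh-h=\Big[\kappa\Big(\frac{X-b}R\Big)-\kappa\Big(\frac XR\Big)\Big]T_b\,\kappa\Big(\frac PL\Big)g+\kappa\Big(\frac XR\Big)(T_b-1)\,\kappa\Big(\frac PL\Big)g .$$
Since $RL\ge1$, this gives
$$\|D_{T_bh-h}\|\le C_0^2\,(b/R+bL)\sqrt B\le2C_0^2\,bL\sqrt B .$$

Take $s=\sqrt{A/B}/(50C_0^2)$, $a=s/R$ and $b=s/L$. Then Proposition 7 applies to $S=D_g/\sqrt A$ and $Z=D_h/\sqrt A$. By (3), it yields
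$$\frac{s^2}{RL}\le2\Big|1-\frac1\rho\Big|+\frac{32}A\,\mathcal T_g(R,L).\qquad∎$$

**Proof of Corollary 4.** By Theorem 3, the conclusion holds whenever $RL\,\mathcal T_g(R,L)\to0$ along a sequence with $RL\ge1$. In case (i), take $R=t^{1/p}$ and $L=t^{1/q}$, and let $t\to\infty$.

In case (ii), let $\varphi$ be the normalized Gaussian. The marginals of $|\mathcal Vg|^2$ are $|g|^2*\varphi^2$ and $|\hat g|^2*\varphi^2$. Since $\varphi$ is even,
$$\mathcal T_g(R,R)\le4\int_{|z|>R}|\mathcal Vg|^2 .$$
For $p\ge2$, Hölder's inequality bounds the right side by a constant times
$$R^{-2s+2d-4d/p}\,\big\|1_{|z|>R}\langle z\rangle^s\mathcal Vg\big\|_{L^p}^2 .$$
In the stated range this is $o(R^{-2})$, as required.

For $1\le p<2$, let $O=\{z:\langle z\rangle^2|\mathcal Vg(z)|>1\}$. The integrable function $|\mathcal Vg|^p\langle z\rangle^{2p-2}$ dominates $|\mathcal Vg|$ on $O$, and it dominates $\langle z\rangle^2|\mathcal Vg|^2$ off $O$. Put $O_R=O\cap\{|z|>R\}$ and $g'=\mathcal V^*(1_{O_R^c}\mathcal Vg)$. Then $g'\in M^2_1$, so $\Delta(g')<\infty$ [G, §11.3].

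The operator $D_\varphi$ is bounded, by (2) and Schur's test. Since $g-g'=\int_{O_R}\mathcal Vg(z)\pi(z)\varphi\,dz$, for large $R$ we have
$$\|D_g-D_{g'}\|\le\|D_\varphi\|\int_{O_R}|\mathcal Vg|\le\sqrt A/2 .$$
Thus $\mathcal G(g',\Lambda)$ is again a frame, respectively a Riesz sequence. Theorem 1 applies to it. ∎

**Proof of Theorem 5.** Let $\mathcal A$ be the algebra of all operators on $\mathbb C^n\oplus\ell^2(\mathbb Z/n\mathbb Z)$, with $\tau=\frac1n\operatorname{Tr}$. Then $\varepsilon=0$. The unitaries $U=\operatorname{diag}(u_j)\oplus M$ and $V=\operatorname{diag}(v_j)\oplus T$ form a $\frac1n$-pair. The operator defined by $D\delta_j=f_j/\sqrt A$ is expanding, and
$$\|\alpha D-D\|_\tau^2=\frac1{nA}\sum_j\|(M-u_j)f_j\|^2,$$
with a similar formula for $\beta$. Proposition 9 gives the first assertion.

If $f_j=\pi(\lambda_j)g$, choose $u_j,v_j$ so that $M\pi(\lambda_j)=u_j\pi(\lambda_j)M$ and $T\pi(\lambda_j)=v_j\pi(\lambda_j)T$. This gives the second assertion. ∎

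## 5. Sharpness: proof of Theorem 2

Let $\varphi(t)=2^{1/4}e^{-\pi t^2}$ and $\Lambda=\rho^{-1/2}\mathbb Z^2$. Since $\rho<1$, the system $\mathcal G(\varphi,\Lambda)$ is a Riesz sequence [SW]. Put $Y=(D_\varphi^*D_\varphi)^{1/2}$, $S=D_\varphi Y^{-1}$ and $g=S\delta_0$.

*Orthonormality.* For $\mu\in\Lambda$ we have $\pi(\mu)D_\varphi=D_\varphi R_\mu$, where $R_\mu$ is a unitary twisted shift with $R_\mu\delta_0=\delta_\mu$. Each $R_\mu$ commutes with $Y$. Hence $S=D_g$, so $\mathcal G(g,\Lambda)$ is orthonormal. It also follows that $\|Y^{-1}\|_\tau=\|Y^{-1}\delta_0\|$.

By Wexler–Raz duality [G, §7.3], orthonormality on $\rho^{-1/2}\mathbb Z^2$ implies that $\mathcal G(g,\rho^{1/2}\mathbb Z^2)$ is a tight frame with bound $1/\rho$.

*A bound for $\|Y^{-1}\|_\tau$.* Let $\sigma$ be the Weierstrass sigma function of $\mathbb Z+i\mathbb Z$. It vanishes on this lattice, it has $\sigma'(0)=1$, and $|\sigma(w)|e^{-\pi|w|^2/2}$ is doubly periodic, hence bounded. So the entire function
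$$\Psi(z)=\frac{\sigma(\sqrt\rho\,z)}{\sqrt\rho\,z}$$
equals $1$ at $0$ and vanishes on $\Lambda\setminus\{0\}$. Moreover,
$$\int_{\mathbb C}|\Psi(z)|^2e^{-\pi|z|^2}\,dA(z)\le C\int_0^\infty\frac{e^{-\pi(1-\rho)t}}{1+\rho t}\,dt\le C\log\frac1{1-\rho}.$$
By the Bargmann transform [G, §3.4], there is $f\in L^2(\mathbb R)$ such that $\|f\|^2$ equals the integral on the left and
$$|\langle f,\pi(x,\xi)\varphi\rangle|=|\Psi(x-i\xi)|\,e^{-\pi(x^2+\xi^2)/2}.$$
After multiplying $f$ by a unimodular constant, $D_\varphi^*f=\delta_0$. Then $Y^{-1}\delta_0=S^*f$, so
$$\|Y^{-1}\|_\tau^2\le\|f\|^2\le C\log\frac1{1-\rho}.\tag{12}$$

*The moments of $g$.* The Gram matrix of $\mathcal G(X\varphi,\Lambda)$ has Gaussian off-diagonal decay, and $\Lambda$ is $1$-separated. Schur's test gives $\|D_{X\varphi}\|\le C$, uniformly in $\rho$. From $M_a\varphi-\varphi=2\pi i\int_0^aM_sX\varphi\,ds$ we get $\|D_{M_a\varphi-\varphi}\|\le C|a|$. By (3), (4) and the second bound in Lemma 8,
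$$\|M_ag-g\|=\|U_aSU_a^*-S\|_\tau\le C|a|\,\|Y^{-1}\|_\tau .$$
Divide by $|a|$ and let $a\to0$. Fatou's lemma gives $\|Xg\|\le C\|Y^{-1}\|_\tau$. The same argument with $V_b$ bounds $\|Pg\|$. By (12), $\Delta(g)\le C\log\frac1{1-\rho}$.

*The matching lower bound.* Let $\mathcal G(g,\Lambda)$ be any orthonormal system with $\rho^+(\Lambda)\ge\rho$. Theorem 1(b) gives $\log\frac1{1-\rho}\le C\Delta(g)+\log\frac1c$. Since $\Delta(g)\ge1/4\pi$, the right side is at most a constant times $\Delta(g)$. ∎
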